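# The Vlasov–Poisson–Landau system is well posed for measurable data as long as the solution stays bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-species Vlasov–Poisson–Landau system and the ion system with massless electrons on $\mathbb T^3$. We prove local existence, uniqueness and continuous dependence for large non-vacuum data that need not be continuous or bounded. Uniqueness at this level is new even for the Landau–Coulomb equation without a field. We also prove that the solution continues as long as its unweighted $L^\infty$ norm stays bounded. As a consequence, bounded decaying data with arbitrary vacuum regions have a solution on an explicit time interval.

## 1. Introduction

### 1.1 The models

Let $\Omega=\mathbb T^3\times\mathbb R^3$, $Y=\partial_t+v\cdot\nabla_x$ and $\nabla=\nabla_v$. With $\Phi(z)=|z|^{-1}(I-z\otimes z/|z|^2)$ and convolutions in $v$, put
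$$A[g]=\Phi*g,\qquad b[g]=\nabla\cdot A[g]=-2\frac{z}{|z|^3}*g,$$
$$Q(g,f)=\nabla\cdot(A[g]\nabla f-b[g]f)=A[g]:\nabla^2f+8\pi gf .$$
We consider
$$YF_i+q_iE\cdot\nabla F_i=Q(G,F_i),\qquad G=\sum_iF_i,\qquad E=-\nabla_x\phi, \tag{1}$$
with data $F_{i,in}\ge0$ of mass one. Write $n_i=\int F_i\,dv$ and $n=\sum_i n_i$. There are three models.

* **(VPL)** Two species, $q_\pm=\pm1$, and $-\Delta_x\phi=4\pi(n_+-n_-)$.
* **(Ion)** One species, $q=1$, $\beta(0)=\beta_{in}>0$, and
$$-\Delta_x\phi=4\pi(n-e^{\beta\phi}),\qquad \frac d{dt}\Big(\frac3{2\beta}+\int_\Omega\frac{|v|^2}2F+\frac1{8\pi}\int_{\mathbb T^3}|E|^2\Big)=0. \tag{2}$$
* **(L)** One species and $E=0$. This is the Landau–Coulomb equation.

In (Ion) the force has the physical sign. This is the sign used in the proofs of [F], although the ion system is displayed there with the opposite one.

### 1.2 Previous results

Guo [G] solved (VPL) globally near a Maxwellian. For large data, the best result I know for (VPL) and (Ion) is Flynn's [F]. He proves local well-posedness when every species satisfies
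$$\|F\|_{\mathfrak E}\simeq\|\langle v\rangle^{15}F\|_{L^2}+\|\langle v\rangle^{10}\langle\nabla_x\rangle^sF\|_{L^2}+\|\langle\nabla_v\rangle^rF\|_{L^2}<\infty,\qquad 1/n_i\in L^\infty,$$
with $s>5/2$ and $r>0$. He remarks that $s>3/2$ is the limit of his method. His solution continues as long as both quantities stay bounded.

More is known for (L).

* Henderson, Snelson and Tarfulea [HST2] proved existence for bounded, polynomially decaying data, and uniqueness for Hölder continuous non-vacuum data.
* Henderson and Wang [HW] weakened the velocity regularity to a logarithmic modulus.
* Wang [W] proved uniqueness of uniformly continuous solutions decaying like $\langle v\rangle^{-44}$, one of which has nondegenerate diffusion.
* Golding and Henderson [GH], and then Golding, Henderson and Silvestre [GHS], showed that a smooth solution continues as long as it is bounded.

For the non-cutoff Boltzmann equation, Deng and Sakamoto [DS] proved a uniqueness theorem for weak solutions. They remark that the Landau operator should also be accessible to their method.

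### 1.3 Results

Set $\nu=3/2$ for (VPL) and (Ion), and $\nu=0$ for (L). Fix
$$k>5+\nu .$$
Our hypotheses are the following.

* **(H1)** $F_{i,in}(x,v)\le\langle v\rangle^{-k}\big(M_0+\langle v\rangle^{-7/2}h(v)\big)$ for some $M_0\ge0$ and $0\le h\in L^2(\mathbb R^3)$.
* **(H2)** There are $\delta>0$, a finite open cover $(U_j)$ of $\mathbb T^3$, bounded sets $V_j\subset\mathbb R^3$ of positive measure, and species $i_j$, such that $F_{i_j,in}\ge\delta$ a.e. on $U_j\times V_j$.

Write $\|g\|_{L^2_a}=\|\langle v\rangle^ag\|_{L^2(\mathbb R^3)}$. The subscript "loc" refers to $v$ only.

**Definition.** A *solution on $[0,T]$* is a nonnegative distributional solution of the initial value problem such that
$$F_i\in L^\infty_{t,x}L^2_a\ \text{ for some }a>7/2,\qquad \nabla F_i\in L^2_{\rm loc},\qquad \operatorname{ess\,inf}n>0 .$$
For (Ion) we require $\beta$ to be positive and continuous, and $\phi(t)\in H^2$. We always use the representative of $F$ that is weakly continuous in time.

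**Theorem 1.** *Assume (H1) and (H2). For each of the three models there is $T^*\in(0,\infty]$ with the following properties.*

**(a)** *There is a solution on $[0,T]$ if and only if $T<T^*$, and it is unique.*

**(b)** *The solution is continuous for $t>0$, and $t^{3/4}\langle v\rangle^kF_i$ is bounded on $(0,T]\times\Omega$ for each $T<T^*$.*

**(c)** *If $T^*<\infty$, then*
$$\sum_i\|F_i(t)\|_{L^\infty(\Omega)}\ge\frac1{8\pi(T^*-t)}\qquad\text{for all }0\le t<T^* .$$

**(d)** *We have $T^*>T_0$, where $T_0>0$ depends only on $k$ and the objects in (H1)–(H2). Suppose a sequence of data satisfies (H1)–(H2) with these same objects and converges to $F_{in}$ in distributions, with the initial values of $\beta$ converging to $\beta_{in}$ for (Ion). Then the solutions converge to $F$ locally uniformly on $(0,T_0]\times\Omega$.*

**Corollary 2 (vacuum).** *Drop (H2) and assume (H1) with $h=0$. Let $T_1=(8\pi\sum_i\|F_{i,in}\|_\infty)^{-1}$. Then there are $F_i\ge0$ solving the system on $[0,T_1)$ in the weak form (4) below, with $\langle v\rangle^kF_i$ bounded on compact time intervals.*

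**Flynn's data are included.** If $F_{in}\in\mathfrak E$, interpolation gives $\langle v\rangle^{11}F_{in}\in L^2_vH^2_x\subset L^2_vC_x$. This is (H1) with $k=15/2$. If $n_{i,in}(x_0)>0$, then for some integer $m$ the set of $v$ with $F_{i,in}(\cdot,v)\ge1/m$ on $B_{1/m}(x_0)$ has positive measure. Compactness of $\mathbb T^3$ gives (H2). Flynn's solutions satisfy our definition, so they are restrictions of ours.

**What is new.**

1. All regularity assumptions of [F], in both $x$ and $v$, are removed. Less decay is needed, and one species may vanish on open subsets of $\mathbb T^3$.
2. Uniqueness requires neither continuity nor boundedness. For the periodic Coulomb case of (L), this removes the continuity assumption of [W] and lowers the decay exponent from $44$ to any $k>5$.
3. The continuation criterion involves no derivative, weight, density bound or field bound. It extends the criterion of [GH] to a self-consistent field. Without collisions, the analogous statement is the global existence theorem for Vlasov–Poisson [P, BR].

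We do not claim global existence, uniqueness in Corollary 2, or finiteness of the $\mathfrak E$ norm up to $T^*$.

Two arguments carry the proof. First, rough data give only $|\nabla F|\lesssim t^{-1/2}$, so the energy estimate for a difference of solutions diverges logarithmically. In the divergent term the difference enters through a velocity average, and averaging gains a power of $t$ (Section 6). Second, a bounded distribution filling velocities up to $R$ can produce a field of size $R^{4/3}$, too large for the usual barriers. We correct the barrier by a Morawetz functional of the fast particles (Section 7).

## 2. Preliminaries

### 2.1 Coefficients and moments

Splitting the integral at an optimal radius gives, in $\mathbb R^3$,
$$\big\||z|^{-s}*g\big\|_\infty\le C\|g\|_p^\gamma\|g\|_\infty^{1-\gamma}\qquad\text{if }\gamma=p(1-s/3)\in(0,1). \tag{3}$$
Define the symmetric matrix $\sigma(v)$ by
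$$\xi\cdot\sigma(v)\xi=\langle v\rangle^{-3}(|\xi|^2+|v\times\xi|^2).$$
Its eigenvalues are $\langle v\rangle^{-3},\langle v\rangle^{-1},\langle v\rangle^{-1}$, and $\sigma(v)\simeq\sigma(v')$ when $|v-v'|\le1$.

**Lemma 3.** *Let $a>7/2$, $\ell>3/2$ and $0<\theta\le1/2$.*

1. *$\pm A[g]\le C\|g\|_{L^2_a}\sigma$. If $g\ge0$, $\|g\|_{L^2_a}\le M$ and $\int g\ge1/M$, then $A[g]\ge c_M\sigma$.*
2. *$\|b[g]\|_6\le C\|g\|_2$. Also $|b[g]|\le C\|g\|_{L^2_a}\langle v\rangle^{-2}+\langle v\rangle^{-a}b_1$, where*
$$\|b_1\|_6\le C\|g\|_{L^2_a},\qquad \|b_1\|_\infty\le C\|g\|_{L^2_a}^{2/3}\|\langle v\rangle^ag\|_\infty^{1/3}.$$
3. *$\|\langle v\rangle^{1-2\theta}A[g]\|_\infty\le C\|g\|_{H^{-1}}^\theta\|g\|_{L^2_\ell}^{1-\theta}$.*

*Proof.* By Cauchy–Schwarz, $|z|^{-1}*|g|\le C\langle v\rangle^{-1}\|g\|_{L^2_\ell}$.

Part 1 is standard (compare [F, Lemma 2.1]). Since $v\cdot\Phi(v-w)v=w\cdot\Phi(v-w)w$, both $|A[|g|]|$ and $v\cdot A[|g|]v$ are at most $C\langle v\rangle^{-1}\|g\|_{L^2_a}$. This gives the upper bound.

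For the lower bound let $|\xi|=1$ and use $\xi\cdot\Phi(z)\xi=|z\times\xi|^2/|z|^3$. There are $R,\varepsilon$ depending on $M$ such that mass at least $1/(2M)$ lies in $B_R$ at distance at least $\varepsilon$ from the line $v+\mathbb R\xi$. For such $w$,
$$|(v-w)\times\xi|\ge\max(\varepsilon,|v\times\xi|-R),\qquad |v-w|\le C\langle v\rangle .$$
The lower bound follows.

For part 2, split the integral at $|v-w|=\langle v\rangle/2$ and take $b_1=C|z|^{-2}*(\langle\cdot\rangle^a|g|)$. Then apply the Hardy–Littlewood–Sobolev inequality and (3).

For part 3, use $|\hat\Phi(\xi)|\le C|\xi|^{-2}$ and split frequencies at $1/L$ and $L\ge1$:
$$\|A[g]\|_\infty\le C\big(L^{-1}\|g\|_1+L^{1/2}\|g\|_{H^{-1}}+L^{-1/2}\|g\|_2\big).$$
Optimizing gives $\|A[g]\|_\infty\le C\|g\|_{H^{-1}}^{1/2}\|g\|_{L^2_\ell}^{1/2}$. Interpolate this with the first line of the proof. ∎

Let $\psi$ be locally Lipschitz and $C^2$ in $v$, with $|\nabla^j\psi|\le C\langle v\rangle^{2-j}$ for $j\le2$ and $|Y\psi|\le C\langle v\rangle^2$. Cutting off in $v$ and using Lemma 3, we see that solutions satisfy
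$$\frac d{dt}\int_\Omega F_i\psi=\int_\Omega F_i\Big(Y\psi+(q_iE+2b[G])\cdot\nabla\psi+A[G]:\nabla^2\psi\Big). \tag{4}$$
Hence $\partial_tn_i+\nabla_x\cdot j_i=0$, where $j_i=\int vF_i\,dv$ is bounded. For $\psi=|v|^2/2$ the collision terms cancel after summing over $i$ and symmetrizing, so
$$\frac d{dt}\int_\Omega\frac{|v|^2}2G=\sum_iq_i\int E\cdot j_i\,dx. \tag{5}$$
In particular, mass and total energy are conserved in all three models.

### 2.2 Comparison

We use the following standard fact. Suppose $f\in L^\infty_tL^2\cap L^2_{t,x}H^1_v$ has bounded $v$-support and $Yf\in L^2_{t,x}H^{-1}_v+L^1_tL^2$. Then $f\in C_tL^2$, and $Yf$ may be tested against $\eta^2f$ or $\eta^2f_+$ for Lipschitz $\eta$. To see this, mollify in $x$, which commutes with $Y$, and use the usual parabolic chain rule.

Let $E(t,x)$ be bounded and $0\le G\in L^\infty_{t,x}L^2_a\cap L^1_tL^\infty_{x,v}$. Write $A=A[G]$, $b=b[G]$ and
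$$\mathcal Lf=Yf+E\cdot\nabla f-Q(G,f).$$
We write $\mathcal L_i$ when $E$ is replaced by $q_iE$.

**Lemma 4.** *Suppose $f\in L^\infty_tL^2_{\rm loc}$, $\nabla f\in L^2_{\rm loc}$, $f_+\in L^\infty_tL^2$ and $0\ge\mathcal Lf\in L^1_tL^2_{\rm loc}$. Let $\eta$ be bounded and locally Lipschitz, with $Y\eta$ and $\nabla\eta$ bounded on $\{f>0\}$. Then*
$$\frac d{dt}\int\eta^2f_+^2+\int\eta^2A\nabla f_+\cdot\nabla f_+\le\int f_+^2\Big[(Y+(E+b)\cdot\nabla)\eta^2+4A\nabla\eta\cdot\nabla\eta+8\pi G\eta^2\Big]. \tag{6}$$
*In particular, $f(0)\le0$ implies $f\le0$.*

*Proof.* If $\eta$ has bounded $v$-support, test with $2\eta^2f_+$. Use $\nabla\cdot b=-8\pi G$ and Cauchy–Schwarz for the form $A\ge0$. In general, multiply $\eta$ by a cutoff at $|v|\sim R$. The extra terms are at most $CR^{-1}(1+\|b(t)\|_\infty)\|f_+\|_2^2$, and $b\in L^1_tL^\infty$ by (3). The last claim follows from $\eta=1$ and Gronwall's inequality. ∎

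### 2.3 Local regularity

Let $\mathcal Q_r=(-r^2,0]\times B_{r^3}\times B_r$. Consider weak solutions $f\in L^\infty_tL^2\cap L^2_{t,x}H^1_v$ of
$$Yf=\nabla\cdot(\mathsf a\nabla f)+\mathsf b\cdot\nabla f+\mathsf s,\qquad \Lambda^{-1}I\le\mathsf a=\mathsf a^T\le\Lambda I,\quad|\mathsf b|\le\Lambda, \tag{7}$$
with measurable coefficients.

**Theorem A** (Golse–Imbert–Mouhot–Vasseur [GIMV]). *For $0<r<r'\le1$ there are $\alpha_0\in(0,1)$ and $C$, depending on $\Lambda,r,r'$, such that solutions in $\mathcal Q_{r'}$ satisfy*
$$\|f\|_{C^{\alpha_0}(\mathcal Q_r)}\le C\big(\|f\|_{L^2(\mathcal Q_{r'})}+\|\mathsf s\|_{L^\infty(\mathcal Q_{r'})}\big).$$
*Nonnegative subsolutions satisfy the same bound for $\sup_{\mathcal Q_r}f$.*

We also need a gradient estimate that uses no time regularity of $\mathsf a$. Related Schauder estimates appear in [HW].

**Lemma 5.** *Let $f$ solve (7) in $\mathcal Q_1$. Suppose $|\mathsf a(t,x,v)-\mathsf a(t,x',v')|\le\Lambda(|x-x'|+|v-v'|)^\alpha$ for some $\alpha\in(0,1)$. Then*
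$$\|\nabla f\|_{L^\infty(\mathcal Q_{1/2})}\le C_{\Lambda,\alpha}\big(\|f\|_{L^2(\mathcal Q_1)}+\|\mathsf s\|_\infty\big).$$

*Proof.* First let everything be smooth. Put $\mathcal A=\|f\|_{L^2(\mathcal Q_{3/4})}+\|\mathsf s\|_{L^\infty(\mathcal Q_{3/4})}$, so that $|f|\le C\mathcal A$ on $\mathcal Q_{2/3}$. Let $m(\rho)=\sup_{\mathcal Q_\rho}|\nabla f|$. Take $\frac12\le\rho<\rho'\le\frac23$ and $r=\varepsilon(\rho'-\rho)$.

Move a given point of $\mathcal Q_\rho$ to the origin by a Galilean change of variables. This preserves the hypotheses, and $|\nabla f|\le m(\rho')$ on the new $\mathcal Q_r$. Let $\mathsf a_0(t)=\mathsf a(t,0,0)$. Let $\chi=\chi_1(t/r^2,x/r^3)\chi_2(v/r)$ be a cutoff for $\mathcal Q_r$, with both factors equal to one near the origin. Then $(Y-\mathsf a_0:\nabla^2)(\chi f)=\nabla\cdot S_1+S_0$, where
$$S_1=\chi(\mathsf a-\mathsf a_0)\nabla f-2f\mathsf a_0\nabla\chi,$$
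$$S_0=-\nabla\chi\cdot(\mathsf a-\mathsf a_0)\nabla f+\chi(\mathsf b\cdot\nabla f+\mathsf s)+f(Y\chi+\mathsf a_0:\nabla^2\chi).$$
Since $|\nabla\chi|\le C|v|/r^2$,
$$|S_1|\le C(|x|+|v|)^\alpha m(\rho')+C|v|r^{-2}\mathcal A,\qquad|S_0|\le Cr^{\alpha-1}m(\rho')+Cr^{-2}\mathcal A .$$

The fundamental solution of $Y-\mathsf a_0(t):\nabla^2$ from $(-\tau,y,w)$ to $(0,x,v)$ is a Gaussian in $(y,w)$. Its mean is $(x-\tau v,v)$ and its covariance is comparable to $\operatorname{diag}(\tau^3I,\tau I)$. Duhamel's formula and an integration by parts in $w$ give
$$|\nabla f(0)|\le C\int_0^{r^2}\!\!\iint\Big(\frac{|S_1|}\tau+\frac{|S_0|}{\sqrt\tau}\Big)\frac{e^{-c|y|^2/\tau^3-c|w|^2/\tau}}{\tau^6}\,dy\,dw\,d\tau\le Cr^\alpha m(\rho')+\frac{C\mathcal A}r .$$
For small $\varepsilon$ we get $m(\rho)\le\frac14m(\rho')+C\mathcal A/(\rho'-\rho)$. Iterating along $\rho_j=\frac23-\frac16 2^{-j}$ gives $m(\frac12)\le C\mathcal A$.

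In general, extend $\mathsf a,\mathsf b$ to all of space with the same bounds. Let $\zeta$ be a cutoff for $\mathcal Q_1$ equal to one on $\mathcal Q_{7/8}$. Then $\zeta f$ solves (7) with zero data and a source in $L^2_{t,x}H^{-1}_v$ that equals $\mathsf s$ on $\mathcal Q_{7/8}$. Mollify the coefficients and this source. The corresponding solutions are smooth by Hörmander's theorem, and converge to $\zeta f$ in $L^2_{t,x}H^1_v$ by the energy estimate. Apply the smooth case and pass to the limit. ∎

## 3. Massless electrons

We show that in (Ion) the field is a function of the density at the same time. The conserved electron entropy used for this comes from [BGNS].

Let $0\le n\le M$, $\int n=1$ and $\Theta=1/\beta>0$. The equation
$$-\Theta\Delta_x u=4\pi(n-e^u)$$
has a unique solution $u\in H^2(\mathbb T^3)$ [BGNS], and $\phi=\Theta u$. Testing with $(u-\log M)_+$ gives $e^u\le M$, so $\|E\|_\infty\le CM$. Since $\int e^u=1$, $u$ vanishes somewhere, and so $\|u\|_{W^{1,\infty}}\le CM/\Theta$. Define
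$$S=\int ue^u\in[0,\log M],\qquad\Sigma(n,\Theta)=\tfrac32\log\Theta-S,\qquad W(n,\Theta)=\tfrac32\Theta+\tfrac1{8\pi}\|E\|_2^2 .$$

**Lemma 6.**

1. *For each such $n$ and each $\Sigma_0\in\mathbb R$, exactly one $\Theta$ satisfies $\Sigma(n,\Theta)=\Sigma_0$. It obeys $1\le\Theta e^{-2\Sigma_0/3}\le M^{2/3}$. The pair $(\Theta,E)\in\mathbb R\times L^2$ is continuous in $(n,\Sigma_0)\in H^{-1}\times\mathbb R$. For fixed $\Sigma_0$, $\|E_1-E_2\|_2\le C\|n_1-n_2\|_{H^{-1}}$.*
2. *Given (4), the Poisson equation, and a positive continuous $\beta$, the energy law in (2) holds if and only if $\Sigma(n(t),\Theta(t))$ is constant.*

*Proof.* Subtract the equations for $(n_1,\Theta_1)$ and $(n_2,\Theta_2)$ and test with $u_1-u_2$. This shows that $u\in H^1$, and hence $\Sigma$ and $W$, are Lipschitz functions of $(n,\Theta)\in H^{-1}\times\mathbb R$, for $\Theta$ in compact subsets of $(0,\infty)$. Along any Lipschitz curve $(n,\Theta)$ we have $\dot S=\int u\,\partial_t(e^u)$. Therefore
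$$\dot W=\tfrac32\dot\Theta+\langle\dot n-\partial_te^u,\phi\rangle=\langle\dot n,\phi\rangle+\Theta\dot\Sigma . \tag{8}$$

Convexity of $\rho\log\rho$ gives
$$\int u_2(e^{u_1}-e^{u_2})\le S_1-S_2\le\int u_1(e^{u_1}-e^{u_2}).$$
So testing the difference of the equations with $\phi_1-\phi_2$ gives
$$\tfrac1{4\pi}\|E_1-E_2\|_2^2+(\Theta_1-\Theta_2)(S_1-S_2)\le\int(n_1-n_2)(\phi_1-\phi_2). \tag{9}$$
Taking $n_1=n_2$ shows that $S$ is nonincreasing in $\Theta$. Thus $\partial_\Theta\Sigma\ge3/(2\Theta)$, and $\partial_\Theta W\ge3/2$ by (8). This gives existence, uniqueness and continuity in part 1. The bounds on $\Theta$ follow from those on $S$. If $\Sigma_1=\Sigma_2$, the second term of (9) is nonnegative, which gives the Lipschitz bound.

For part 2, $n$ is Lipschitz in time with values in $H^{-1}$, and the kinetic energy is Lipschitz by (5). Under either condition, the lower bound on $\partial_\Theta W$ or $\partial_\Theta\Sigma$ forces $\Theta$ to be Lipschitz. Since $\langle\dot n,\phi\rangle=-\int E\cdot j$, (5) and (8) show that the total energy has derivative $\Theta\dot\Sigma$. ∎

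Fix $\Sigma_0=\Sigma(n_{in},1/\beta_{in})$. In all three models we now have $E=E[F(t)]$, with
$$\|E[F]\|_\infty\le C\|n\|_\infty,\qquad\|E[F]-E[\tilde F]\|_2\le C\sum_i\|n_i-\tilde n_i\|_{H^{-1}}, \tag{10}$$
where $C$ is an absolute constant.

## 4. Linear estimates

Fix $a\in(7/2,k-3/2)$ and $T\le1$. In this section $E$ is bounded, with $E=0$ if $\nu=0$, and on $(0,T)$
$$\|G(t,x,\cdot)\|_{L^2_a}\le M,\qquad\int G\,dv\ge1/M,\qquad0\le G\le Mt^{-3/4}\langle v\rangle^{-k}. \tag{11}$$
Constants depend on $k,a,M$ and $\|E\|_\infty$. By Lemma 3,
$$A\simeq\sigma,\qquad |b|\le Ct^{-1/4}\langle v\rangle^{-2}.$$

For $f_0\in L^2(\Omega)$, the problem $\mathcal Lf=0$, $f(0)=f_0$ has a solution $f=\mathcal Sf_0$ with
$$\|f\|_{L^\infty_tL^2}+\|\sigma^{1/2}\nabla f\|_{L^2}\le C\|f_0\|_2 .$$
Indeed, use Galerkin's method on $\mathbb T^3\times B_R$ with Dirichlet conditions and let $R\to\infty$. By Lemma 4 the solution is unique and $\mathcal S$ preserves order.

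We use the anisotropic rescaling of [CSS]. For $z_0=(t_0,x_0,v_0)$ let $D=\sigma(v_0)^{1/2}$. Then
$$|D|=\langle v_0\rangle^{-1/2},\qquad|D^{-1}|=\langle v_0\rangle^{3/2},\qquad\det D=\langle v_0\rangle^{-5/2}.$$
For a solution $f\ge0$ and $r\le1/2$, put
$$f^\sharp(s,y,u)=f(t_0+r^2s,\ x_0+r^2sv_0+r^3Dy,\ v_0+rDu).$$
This solves (7) in $\mathcal Q_1$ with
$$\mathsf a=D^{-1}AD^{-1}\simeq I,\qquad\mathsf b=-rD^{-1}(b+E),\qquad\mathsf s=8\pi r^2Gf^\sharp .$$
Suppose $\mathsf b$ and $r^2G$ are bounded by a constant. Then $e^{-Cs}f^\sharp$ is a subsolution without source. Applying Theorem A first to it and then to $f^\sharp$ gives
$$\|f^\sharp\|_{C^{\alpha_0}(\mathcal Q_{1/2})}\le C\|f^\sharp\|_{L^2(\mathcal Q_1)}. \tag{12}$$
Under (11), this applies whenever $r\le\min(\sqrt{t_0}/2,\langle v_0\rangle^{-\nu})$.

For $h\in L^2(\mathbb R^3)$ define
$$h_t(v)=\Big(t^{-3/2}\int\big(1+|v-w|/\sqrt t\big)^{-4}h(w)^2\,dw\Big)^{1/2}.$$
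Then $\|h_t\|_2\le C\|h\|_2$ and $\|h_t\|_\infty\le t^{-3/4}\|h\|_2$. Also $h_t(v)\simeq h_{t'}(v')$ when $t\simeq t'$ and $|v-v'|\lesssim\sqrt t$.

**Lemma 7.**

1. *$\mathcal S\langle v\rangle^{-k}\le e^{Ct^{1/4}}\langle v\rangle^{-k}$.*
2. *If $\psi\in C_c^\infty(\Omega)$, then $|\mathcal S\psi-\psi|\le C_\psi t^{1/4}\langle v\rangle^{-k}$.*
3. *If $h\ge0$, then $\mathcal S(\langle v\rangle^{-k-7/2}h)\le C\langle v\rangle^{-k}(\|h\|_2+h_t)$.*

*Proof.* We have $|\mathcal L\langle v\rangle^{-k}|\le Ct^{-3/4}\langle v\rangle^{-k}$ and $|\mathcal L\psi|\le C_\psi t^{-3/4}\langle v\rangle^{-k}$. For large $C$, the function $e^{Ct^{1/4}}\langle v\rangle^{-k}$ is a supersolution, and
$$\mathcal L\big[(e^{Ct^{1/4}}-1)\langle v\rangle^{-k}\big]\ge t^{-3/4}\langle v\rangle^{-k}.$$
Comparison gives parts 1 and 2.

Let $f$ be the function in part 3, and first suppose $t_0\langle v_0\rangle^3\le1$. Following Aronson's method of exponential weights [A], put $L=(\langle v_0\rangle/t_0)^{1/2}$ and
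$$\Psi=\min\Big\{L,\ \frac{|D^{-1}(v-v_0)|}{t_0^{1/2}}+\min_{l\in\mathbb Z^3}\frac{|D^{-1}(x-x_0-(t-t_0)v-l)|}{t_0^{3/2}}\Big\}.$$
For $0\le t\le t_0$ we have $Y\Psi=0$ and $|D\nabla\Psi|\le2t_0^{-1/2}$. Also $\Psi=L$ unless $|v-v_0|<1$. Hence
$$A\nabla\Psi\cdot\nabla\Psi+|E\cdot\nabla\Psi|\le C/t_0,\qquad|b\cdot\nabla\Psi|\le Ct^{-1/4}t_0^{-1/2}.$$
Apply (6) with $\eta^2=e^{-\Psi}$ and use Gronwall's inequality. Integrating the initial value in $x$ first, we get
$$\sup_{t\le t_0}\int f^2e^{-\Psi}\le C\int f^2e^{-\Psi}\Big|_{t=0}\le Ct_0^6\det D\,\langle v_0\rangle^{-2k-7}h_{t_0}(v_0)^2+Ce^{-L}\|h\|_2^2 .$$

On the cylinder with $r=\sqrt{t_0}/2$ we have $\Psi\le1$. So (12) bounds $f(z_0)^2$ by $Ct_0^{-6}(\det D)^{-2}$ times the last display. Since $L\ge\max(t_0^{-1/2},\langle v_0\rangle^{1/2})$, the factor $e^{-L}$ absorbs all powers of $t_0^{-1}$ and $\langle v_0\rangle$. Thus
$$f\le C\langle v\rangle^{-k}\big(\langle v\rangle^{-9/4}h_t+\|h\|_2\big)\qquad\text{where }t\langle v\rangle^3\le1 .$$

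In the layer $\frac12\le t\langle v\rangle^3\le1$ this gives $f\le C_1\|h\|_2\langle v\rangle^{-k}$. Apply (6) to $g=f-C_1\|h\|_2e^{Ct^{1/4}}\langle v\rangle^{-k}$ with $\eta=\zeta(t\langle v\rangle^3)$, where $\zeta=0$ on $[0,\frac12]$ and $\zeta=1$ on $[1,\infty)$. Derivatives of $\eta$ are supported where $g_+=0$, and $\eta=0$ at $t=0$. So $\eta g_+=0$, which proves part 3 in the remaining region. ∎

## 5. Local existence

**Proposition 8.** *Under (H1)–(H2) there is a solution on $[0,T_0]$, where $T_0\le1$ depends only on $k$ and the objects in (H1)–(H2). With $H=1+h_t(v)$, it satisfies*
$$F_i\le C\langle v\rangle^{-k}H,\qquad|\nabla F_i|\le Ct^{-1/2}\langle v\rangle^{3/2+\nu-k}H. \tag{13}$$

*Proof.* **Step 1: an invariant set.** Let $\mathcal K\subset L^2((0,T_0)\times\Omega)$ consist of the families $F_i\ge0$ that have mass one for a.e. $t$ and whose sum satisfies (11). This set is closed and convex. Put
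$$n_0=\delta\min_j|V_j|,\qquad C_*=(M_0+2)\|\langle v\rangle^{a-k}\|_2+\|h\|_2+2 .$$
Fix $M\ge\max(2/n_0,2C_*)$ so large that $\mathcal K$ contains the standard Maxwellians.

For $F\in\mathcal K$ let $f_i$ solve $\mathcal L_if_i=0$, $f_i(0)=F_{i,in}$, with coefficients $G$ and $E[F]$. By (10), Section 4 applies with constants depending on $M$. To keep these constants out of the leading terms, we split the data into a smooth part and a small part.

Choose $0\le h'\in C_c^\infty$ with $\|h-h'\|_2\le\varepsilon\le1$. Then
$$F_{i,in}\le\langle v\rangle^{-k}(M_0+h')+\langle v\rangle^{-k-7/2}|h-h'|,$$
and Lemma 7 gives
$$\langle v\rangle^kf_i\le M_0+h'+C_\varepsilon t^{1/4}+C\varepsilon+C(h-h')_t .$$

For the lower bound, let $(\chi_j)$ be a smooth partition of unity subordinate to $(U_j)$. Then $F_{i,in}\ge\delta\sum_{j:\,i_j=i}\chi_j(x)1_{V_j}(v)$. Mollifying in $v$ gives $\psi_i\in C_c^\infty(\Omega)$ and $h''\ge0$ with
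$$\sum_i\int\psi_i\,dv\ge n_0,\qquad F_{i,in}\ge\psi_i-\langle v\rangle^{-k-7/2}h'',\qquad\|h''\|_2\le\varepsilon .$$
By Lemma 7, $\sum_i\int f_i\,dv\ge n_0-C_\varepsilon t^{1/4}-C\varepsilon$.

Choose $\varepsilon$ small, and then $T_0$ small. We obtain
$$\|f_i\|_{L^2_a}\le C_*,\qquad t^{3/4}\langle v\rangle^kf_i\le1,\qquad\sum_i\int f_i\,dv\ge n_0/2 .$$
The linear equation conserves mass and sign, so $(f_i)\in\mathcal K$.

**Step 2: a fixed point.** By (12), the images $(f_i)$ are equicontinuous on compact subsets of $(0,T_0]\times\Omega$. With the first bound in (11), they are precompact in $L^2$.

If $F^m\to F$ in $\mathcal K$, then $F^m\to F$ in $L^2_{t,x}L^2_2$ by interpolation. By Lemma 3 and (10), the coefficients $A,b,E$ converge in $L^2_{\rm loc}$. The gradients of the linear solutions are bounded in $L^2_{\rm loc}$, so every limit point solves the limiting linear problem. That problem has one solution, so the map is continuous.

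Schauder's theorem gives a fixed point. It is a solution, by Lemma 6 in the case of (Ion). Lemma 7 gives the first bound in (13).

**Step 3: the gradient.** Use (12) with $r=\frac12\sqrt{t_0}\langle v_0\rangle^{-\nu}$. Let $d=|x-x'|t^{-3/2}+|v-v'|t^{-1/2}$. For $d\le4$ and $0<\alpha\le\alpha_0$ we claim that
$$|G(t,x',v')-G(t,x,v)|\le C\langle v\rangle^{-k}H(t,v)\,(\langle v\rangle^6d)^\alpha . \tag{14}$$
Indeed, in the coordinates centred at $(t,x,v)$ the displacement is at most $8\langle v\rangle^6d$. If this is small, (12) applies. Otherwise the first bound in (13) suffices.

Choose $\alpha$ so that $a+6\alpha<k-3/2$. We have
$$A(t,x',v')-A(t,x,v)=A[g](v),\qquad g(w)=G(t,x',w+v'-v)-G(t,x,w),$$
and $\|g\|_{L^2_a}\le Cd^\alpha$ by (14). For two points of a rescaled cylinder at the same time, $d\le|y-y'|+|u-u'|\le4$. By Lemma 3(1), the matrix $\mathsf a$ therefore satisfies the hypothesis of Lemma 5, uniformly in $z_0$. Hence $r|D\nabla F_i|\le C\langle v_0\rangle^{-k}H(t_0,v_0)$ on the image of $\mathcal Q_{1/2}$. This is the second bound in (13). ∎

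## 6. Uniqueness

In this section $\|\cdot\|$ is the norm of $L^2(\Omega)$. The next lemma is a short-time form of velocity averaging, proved in the spirit of [BD]. Its point is that the exponent $4/3$ exceeds the trivial exponent $1$.

**Lemma 9.** *If $Yg=\nabla\cdot S$ on $(0,\tau)$, $g(0)=0$ and $\tau\le1$, then*
$$\int_0^\tau\|g\|^2_{L^2_xH^{-1}_v}\,dt\le C\tau^{4/3}\Big(\sup_{[0,\tau]}\|g\|^2+\int_0^\tau\|S\|^2dt\Big).$$

*Proof.* Extend $g$ and $S$ by zero to $t<0$. Take the Fourier transform in $(x,v)$, with dual variables $(m,\xi)$. For $s\ge0$,
$$\hat g(t,m,\xi)=\hat g(t-s,m,\xi+sm)+i\int_0^s(\xi+s'm)\cdot\hat S(t-s',m,\xi+s'm)\,ds' .$$
Let $\Lambda\ge1$ and $s|m|\le\Lambda$. Divide by $\langle\xi\rangle$ and take the squared norm in $L^2((0,\tau)\times\mathbb R^3_\xi)$.

We have $|\xi+s'm|\le2\Lambda\langle\xi\rangle$, and only $s'\le\tau$ contributes. So the second term gives at most $4\Lambda^2\tau^2\int_0^\tau\!\int|\hat S|^2$. The first term gives at most
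$$\int_0^\tau\!\!\int\langle\xi-sm\rangle^{-2}|\hat g(t,m,\xi)|^2\,d\xi\,dt .$$
For $m\ne0$, the average of $\langle\xi-sm\rangle^{-2}$ over $s\in[0,\Lambda/|m|]$ is at most $\pi/\Lambda$. For $m=0$ take $s=\tau$, so that the first term vanishes. Summing over $m$ gives the constant $C(\tau/\Lambda+\Lambda^2\tau^2)$. Choose $\Lambda=\tau^{-1/3}$. ∎

**Proposition 10.** *Let $F$ be the solution of Proposition 8, and let $\tilde F$ be any solution with the same data. Then $\tilde F=F$ on $[0,\tau]$ for some $\tau>0$.*

*Proof.* Choose $\theta\in(0,\frac12]$ with $k>5+\nu+3\theta$, and put $\ell=\frac32+\theta$. Tildes denote the coefficients of $\tilde F$.

**Step 1: an energy estimate.** Suppose $\langle v\rangle^\ell f\in L^\infty_tL^2$, $\nabla f\in L^2_{\rm loc}$ and
$$Yf=\nabla\cdot(\tilde A\nabla f-\tilde bf-q_i\tilde Ef+J). \tag{15}$$
We claim that, for $\tau\le1$,
$$\sup_{[0,\tau]}\|\langle v\rangle^\ell f\|^2+\int_0^\tau\|\nabla f\|^2\le C\|\langle v\rangle^\ell f(0)\|^2+C\int_0^\tau\|\langle v\rangle^{\ell+3/2}J\|^2 . \tag{16}$$
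Test with $\eta^2f$, where $\eta=\langle v\rangle^\ell\chi(v/R)$ and $\chi$ is a cutoff. Put $\mathcal D=\|\eta\langle v\rangle^{-3/2}\nabla f\|$ and $\mathcal E=\|\langle v\rangle^\ell f\|$.

Since $\tilde A\simeq\sigma$, the diffusion term dissipates at least $c\mathcal D^2-C\mathcal E^2$. The field term equals $q_i\int f^2\eta\,\tilde E\cdot\nabla\eta$ and is $O(\mathcal E^2)$. The remaining terms are at most
$$\|\eta\langle v\rangle^{3/2}(J-\tilde bf)\|\,(\mathcal D+C\mathcal E).$$
By Lemma 3(2) and the Gagliardo–Nirenberg inequality,
$$\|\eta\langle v\rangle^{3/2}\tilde bf\|\le C\mathcal E+C\|\eta\langle v\rangle^{-3/2}f\|_{L^2_xL^3_v}\le\varepsilon\mathcal D+C_\varepsilon\mathcal E .$$
Absorb the terms in $\mathcal D$, integrate in time, let $R\to\infty$ and apply Gronwall's inequality. This proves (16).

**Step 2: the difference.** Let $f_i=\tilde F_i-F_i$ and $g=\sum_if_i$. Then $f_i$ solves (15) with zero data and
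$$J_i=A[g]\nabla F_i-b[g]F_i-q_i(\tilde E-E)F_i .$$
Set
$$X=\sum_i\Big(\sup_{[0,\tau]}\|\langle v\rangle^\ell f_i\|^2+\int_0^\tau\big(\|\nabla f_i\|^2+\|J_i\|^2\big)dt\Big).$$
Applying (16) to each solution, with its own coefficients and $J=0$, gives $\nabla F_i,\nabla\tilde F_i\in L^2$. With Lemma 3, this shows that $X<\infty$.

Since $\tilde b\in L^\infty_{t,x}L^6_v$, the full flux in (15) has squared $L^2$ norm at most $CX$. By Lemma 9,
$$\frac1t\int_0^t\|g\|^2_{L^2_xH^{-1}_v}\le Ct^{1/3}X\qquad(0<t\le\tau). \tag{17}$$

**Step 3: closing the estimate.** For $\gamma>3/2$ we have $\|\langle v\rangle^{-\gamma}H\|_{L^2_v}\le C$ and $\|\langle v\rangle^{-\gamma}H\|_{L^3_v}\le Ct^{-1/4}$. By (13) and the choice of $\theta$, uniformly in $x$,
$$\|\langle v\rangle^{\ell+\frac12+2\theta}\nabla F_i\|_{L^2_v}\le Ct^{-1/2},\qquad\|\langle v\rangle^{\ell+\frac32}F_i\|_{L^3_v}\le Ct^{-1/4},\qquad\|\langle v\rangle^{\ell+\frac32}F_i\|_{L^2_v}\le C .$$
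Estimate the three terms of $J_i$ by Lemma 3(3), Lemma 3(2) and (10), respectively. With Hölder's inequality in $x$,
$$\|\langle v\rangle^{\ell+3/2}J_i(t)\|^2\le Ct^{-1}\|g(t)\|_{L^2_xH^{-1}_v}^{2\theta}X^{1-\theta}+Ct^{-1/2}X .$$
By Jensen's inequality and (17), the first term has integral at most $Ct^{\theta/3}X$ over $[t/2,t]$. Sum over dyadic intervals and use (16):
$$X\le C(\tau^{\theta/3}+\tau^{1/2})X .$$
So $X=0$ for small $\tau$. ∎

**The maximal solution.** Call a solution on $[0,T]$ *regular* if $t^{3/4}\langle v\rangle^kF$ is bounded. Proposition 8 produces one. By (12), a regular solution is continuous for $t>0$. So for $t>0$, $F(t)$ satisfies (H1) with $h=0$, and it satisfies (H2) because $n>0$.

It follows that a regular solution agrees with any other solution with the same data on their common interval. Indeed, at the last time up to which they agree, Proposition 10 shows that both coincide for a while with the solution restarted by Proposition 8.

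Let $T^*$ be the supremum of the times $T$ for which a regular solution exists on $[0,T]$. We obtain a solution $F$ on $[0,T^*)$ that is unique and satisfies Theorem 1(b).

## 7. Bounded solutions keep their decay

Without a field, the following estimate is due to Golding and Henderson [GH]. The splitting into slow and fast particles goes back to the Vlasov–Poisson theory [P, BR]. Multipliers of Morawetz type for transport equations appear in [LP].

**Proposition 11.** *Let $0<t_0<T<T^*$, and suppose $G\le K$ on $[t_0,T]$. Then*
$$\langle v\rangle^kF_i(t)\le Ce^{C(t-t_0)}\qquad\text{on }[t_0,T].$$
*The constant depends only on $k$, $K$, an upper bound for $\|\langle v\rangle^kG(t_0)\|_\infty$ and, for (Ion), an upper bound for $|\Sigma_0|$.*

*Proof.* We regard functions of $x$ as periodic on $\mathbb R^3$. Conservation of mass and energy gives $\int_\Omega\langle v\rangle^2G\le C$. For $0\le g\le K$ and any $v$,
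$$\Big(\int g\,dw\Big)^{5/3}\le C\int|w-v|^2g\,dw. \tag{18}$$
Hence $\|n\|_{5/3}\le C$.

For (Ion) we have $\Theta\ge e^{2\Sigma_0/3}$, and $\int u\le0$ by Jensen's inequality. The Green function $\mathcal G$ of $\mathbb T^3$ is bounded below and lies in $L^{5/2}$. Therefore
$$u\le4\pi\Theta^{-1}\mathcal G*(n-e^u)\le C .$$
So in every model
$$|E(t,x)|\le C+C\int_{|z|<1}\frac{n(t,x+z)}{|z|^2}\,dz. \tag{19}$$

Let $R,L\ge1$. In Steps 1–3 we assume
$$n\le LR^3\quad\text{on }[t_1,t_2]\subset[t_0,T]. \tag{20}$$
Constants $C$ are independent of $R$ and $L$, and constants $C_L$ are independent of $R$. By (3) and (19),
$$|A|\le C_LR^2,\qquad|b|\le C_LR,\qquad|E|\le C_LR^{4/3}. \tag{21}$$
Put
$$P=R^{3/4},\qquad r=R^{-2},\qquad\omega=(R^2+|v|^2)^{1/2},\qquad\kappa(z)=\frac1{4r}\Big(1+\frac{|z|}r\Big)^{-5/4}.$$
Let $0\le\chi(w)\le1$ vanish for $|w|\le P$, equal one for $|w|\ge2P$, and satisfy $|\nabla^j\chi|\le CP^{-j}$. The energy bound gives
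$$\int_{\mathbb T^3}\int_{|w|\ge P}|w|^jG\le CP^{j-2}\qquad(j=0,1,2). \tag{22}$$

**Step 1: the field.** Define
$$I(t,x,v)=\int_{|z|<1}\int\kappa(z)|w-v|^2\chi(w)G(t,x+z,w)\,dw\,dz .$$
We claim that
$$k|E(t,x)|\le I(t,x,v)+C_LR\qquad\text{for every }v. \tag{23}$$
Let $n'=\int\chi G\,dw$. Since $n-n'\le CP^3$, (3) shows that $n-n'$ contributes at most $CP^{4/3}=CR$ to (19). The contribution of $n'$ from $|z|<r$ is at most $CLR^3r=CLR$. For $r<|z|<1$ use Young's inequality:
$$\frac{n'}{|z|^2}\le\varepsilon\kappa\,(n')^{5/3}+C_\varepsilon\kappa^{-3/2}|z|^{-5}.$$
By (18), the first term integrates to at most $C\varepsilon I$. The second integrates to at most
$$C_\varepsilon r^{-1/2}\int_{|z|>1}|z|^{-25/8}dz\le C_\varepsilon R .$$
A small $\varepsilon$ gives (23).

**Step 2: the corrector.** Let $0\le\zeta\le1$ be smooth, equal to one on $B_1$ and supported in $B_2$. Put
$$Z(z)=\zeta(z)\frac z{|z|}\Big(1-(1+|z|/r)^{-1/4}\Big).$$
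Then $Z$ is Lipschitz and $|Z|\le1$. Without the factor $\zeta$, its Jacobian is symmetric with radial eigenvalue $\kappa$. The tangential eigenvalue is at least $\kappa$, by concavity of the radial profile. Hence
$$\xi\cdot\nabla_zZ(z)\,\xi\ge\big(\kappa1_{|z|<1}-C1_{|z|<2}\big)|\xi|^2 .$$
Define
$$N(t,x,v)=\int_{\mathbb R^3}\int_{\mathbb R^3}\psi\,G(t,y,w)\,dw\,dy,\qquad\psi=Z(y-x)\cdot(w-v)\,\chi(w).$$
This function is affine in $v$. By (22), $|N|\le C\omega P^{-2}$ and $|\nabla N|\le CP^{-2}$.

Apply (4) in the variables $(y,w)$ to the periodization of $\psi$. It shows that $N$ is locally Lipschitz and
$$YN=\iint(w-v)\cdot\nabla_zZ(y-x)(w-v)\,\chi G+\sum_i\iint F_i\Big((q_iE+2b)\cdot\nabla_w\psi+A:\nabla_w^2\psi\Big).$$
By (22), the first integral is at least $I-C\omega^2P^{-2}$. For $j=1,2$ we have $|\nabla_w^j\psi|\le C\omega P^{-j}1_{|w|\ge P}$. So by (21) and (22), the sum is bounded in absolute value by
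$$C_L\,\omega P^{-2}\big(R^{4/3}P^{-1}+R^2P^{-2}\big)\le C_L\,\omega^2P^{-2}.$$
Therefore $\mathcal M=P^2N/\omega^2$ satisfies
$$|\nabla^j\mathcal M|\le C\omega^{-1-j}\quad(j=0,1,2),\qquad Y\mathcal M\ge\frac{P^2I}{\omega^2}-C_L . \tag{24}$$

**Step 3: the barrier.** Let $\bar F=e^{\Lambda(t-t_1)+\mathcal M}(R/\omega)^k$. Then $|\nabla^2\bar F|\le C\omega^{-2}\bar F$. By (21), (24) and $G\le K$,
$$\frac{\mathcal L_i\bar F}{\bar F}\ge\Lambda+\frac{P^2I}{\omega^2}-\frac{k|E|}\omega-C_L .$$
If $\omega\le P^2$, the two middle terms sum to at least $(I-k|E|)/\omega\ge-C_L$, by (23). If $\omega>P^2=R^{3/2}$, then $|E|/\omega\le C_L$ by (21). So $\bar F$ is a supersolution for some $\Lambda=\Lambda_L$ independent of $R$.

Suppose now that
$$|v|^kF_i(t_1)\le KR^k\quad\text{for all }i. \tag{25}$$
Since $F_i\le K$, this gives $F_i(t_1)\le2^kK(R/\omega)^k$. As $|\mathcal M|\le C$, comparison yields
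$$F_i\le C_1e^{\Lambda_L(t-t_1)}(R/\omega)^k\quad\text{on }[t_1,t_2], \tag{26}$$
with $C_1\ge2^kK$ independent of both $R$ and $L$.

**Step 4: iteration.** For $t-t_1\le1/\Lambda_L$, (26) implies $n\le C_2R^3$, with $C_2\ge1$ independent of $R$ and $L$. Fix $L=2C_2$ and $\tau=1/\Lambda_L$.

The function $\|n(t)\|_\infty$ is continuous on $[t_0,T]$, because $F$ is regular. By a continuity argument, (25) alone therefore implies (20) and (26) up to time $\min(t_1+\tau,T)$. At that time (25) holds with $R$ replaced by $C_3R$, where $C_3=(eC_1/K)^{1/k}$. Neither $\tau$ nor $C_3$ depends on $R$, so iterating from $t_0$ proves the proposition. ∎

## 8. Proofs of the main results

### Theorem 1(c)

Suppose $T^*<\infty$ and that $F$ is bounded on $[t_0,T^*)$, where $t_0=T^*/2$. By Proposition 11, $\langle v\rangle^kF$ is bounded there, and hence so are $A$ and $E$. We show that no vacuum forms. Without a field, spreading of positivity was proved in [HST1].

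Fix a species $i$ and $t_1\in(t_0,T^*)$. We first prove that $F_i(t_1)>0$ everywhere. Choose $(x_0,v_0)$ and $r<1/4$ such that $F_i(t_0)$ has a positive lower bound on $B_r(x_0)\times B_{2r}(v_0)$. Given $(x_1,v_1)$, take a smooth curve $X(t)$ with $(X,X')=(x_j,v_j)$ at time $t_j$, for $j=0,1$. With $\gamma=1+r^{-2}\sup\operatorname{tr}A$, put
$$y=\gamma(x-X),\qquad\xi=v-X'-y,\qquad p=1-\frac{|y|^2+|\xi|^2}{r^2}.$$
Where $p\ge0$,
$$(Y+q_iE\cdot\nabla-A:\nabla^2)p=\frac2{r^2}\Big(\gamma(|\xi|^2-|y|^2)-\xi\cdot(q_iE-X'')+\operatorname{tr}A\Big)\le2\gamma p+C|\xi| .$$
On $[t_0,t_1]$ the matrix $A$ is uniformly positive on this set. Hence, for some $\Lambda$,
$$\mathcal L_i(p^2)\le4\gamma p^2+Cp|\xi|-c|\xi|^2\le\Lambda p^2 .$$
So the $C^{1,1}$ function $e^{-\Lambda t}p_+^2$ is a subsolution. A small multiple of it lies below $F_i$ at time $t_0$. Thus $F_i(t_1,x_1,v_1)>0$.

Now let $\Lambda'=2\sup(|E|+\operatorname{tr}A)$, the supremum being over $[t_0,T^*)\times\Omega$. Choose $t_1$ with $\Lambda'(T^*-t_1)\le1/2$. By compactness, $F_i(t_1)\ge\delta'>0$ on $\mathbb T^3\times\bar B_1$. The function
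$$\delta'\big(1-|v|^2-\Lambda'(t-t_1)\big)_+^2$$
is a subsolution. Hence $F_i\ge\delta'/16$ on $[t_1,T^*)\times\mathbb T^3\times B_{1/2}$.

So the data $F(t)$, for $t_1\le t<T^*$, satisfy (H1)–(H2) with the same objects and $h=0$. Proposition 8 then extends $F$ beyond $T^*$ as a regular solution, a contradiction.

Thus $K(t)=\sum_i\|F_i(t)\|_\infty$ is unbounded as $t\uparrow T^*$. Comparison with functions of time alone gives $K(t')\le K(t)\exp(8\pi\int_t^{t'}K)$. Integrating this inequality,
$$K(t')\le\frac{K(t)}{1-8\pi K(t)(t'-t)} \tag{27}$$
as long as the denominator is positive. Therefore $8\pi K(t)(T^*-t)\ge1$. ∎

### Theorem 1(a) and (b)

After Section 6, it remains to exclude a solution on $[0,T^*]$ when $T^*<\infty$. Such a solution equals $F$ before $T^*$. So $\|G\|_{L^2_a}\le C$ for some $a>7/2$, $A\simeq\sigma$ and $|E|\le C$, uniformly up to $T^*$.

Let $K$ be the largest value of the functions $F_i$ on $[T^*/2,t]\times\Omega$, attained at $z_0$. By (c), $K\to\infty$ and $t_0\to T^*$ as $t\uparrow T^*$. Rescale the maximizing species at $z_0$ with $r=K^{-1/2}\langle v_0\rangle^{-3/2}$. By (3), $|b|\le CK^{1/3}$ on the cylinder, so $\mathsf b$ and $r^2G$ are bounded. Then (12) gives
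$$K^2\le Cr^{-3}(\det D)^{-1}\langle v_0\rangle^{-2a}=CK^{3/2}\langle v_0\rangle^{7-2a}\le CK^{3/2},$$
which is impossible for large $K$. ∎

### Theorem 1(d)

By (a), $T^*>T_0$. The solutions of the sequence all lie in the same set $\mathcal K$. As in Step 2 of Proposition 8, they are precompact in $L^2$ and locally uniformly for $t>0$.

The initial densities converge weakly in $L^2$, hence strongly in $H^{-1}$. So the values $\Sigma_0$ converge for (Ion). By Lemmas 3 and 6, every limit point is a solution with data $F_{in}$. By (a), it equals $F$. ∎

### Corollary 2

Let $\mu$ be the standard Maxwellian, and let $F^\varepsilon$ be the solution with data $(1-\varepsilon)F_{i,in}+\varepsilon\mu$. Fix $T<T_1$. By Theorem 1(c) and (27), for small $\varepsilon$ these solutions exist on $[0,T]$ and are uniformly bounded.

By Lemma 7(1), the norm $\|\langle v\rangle^kF_i^\varepsilon\|_\infty$ at most doubles on a short interval, whose length may depend on $\varepsilon$. After that interval we apply Proposition 11, whose constant involves no lower bound on the density. Hence $\langle v\rangle^kF^\varepsilon_i\le C$ on $[0,T]$, uniformly in $\varepsilon$. Pass to a weak-$*$ limit along a subsequence.

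The expression
$$YF_i^\varepsilon=\nabla^2:(A^\varepsilon F_i^\varepsilon)-\nabla\cdot\big((2b^\varepsilon+q_iE^\varepsilon)F_i^\varepsilon\big)$$
is bounded in $L^2_{t,x}H^{-2}_v$, and $F_i^\varepsilon$ is bounded in $L^2$. Under these two bounds, the averaging lemma of [DL] states that $\int F_i^\varepsilon\varphi(v)\,dv$ is locally precompact in $L^2_{t,x}$ for every $\varphi\in C_c^\infty$. With the uniform weighted bound, $A^\varepsilon$, $b^\varepsilon$ and $n_i^\varepsilon$ therefore converge strongly in $L^2_{\rm loc}$.

The fields and temperatures converge by (10) and Lemma 6. So (4) and the Poisson equation pass to the limit. For (Ion) the limit has constant $\Sigma$, so Lemma 6 gives the energy law. A diagonal argument as $T\uparrow T_1$ finishes the proof. ∎
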